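\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Corollary~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem*{thmD}{Theorem~D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\BF}{\mathrm{BF}}
\newcommand{\BK}{\mathrm{BK}}
\newcommand{\bchi}{{\boldsymbol\chi}}
\newcommand{\bpsi}{{\boldsymbol\psi}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
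\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title[Eisenstein components of cycle classes]{Eisenstein components of diagonal cycles and Heegner classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $\Lambda$-adic diagonal class on a product of three modular towers lifts to cohomology with compact supports in two variables, and that the Eisenstein components of this lift are the Beilinson--Flach and Beilinson--Kato classes. Likewise, the Eisenstein component of the big Heegner class is the two-variable system of elliptic units. These identities are integral and hold over the whole of weight space, and their proof uses neither reciprocity laws nor hypotheses on Selmer groups. Modulo a Kubota--Leopoldt $p$-adic $L$-function they descend to the compactified curves. At an irregular weight-one Eisenstein series of arbitrary conductors, they determine the full specialization of the diagonal and Heegner classes, which was previously known only conditionally. The same method shows that the Bloch--Kato Selmer group of $f\otimes\operatorname{Sym}^2B$ has dimension one and is spanned by an algebraic cycle, for every semistable elliptic curve $B/\Q$ and an explicit infinite set of newforms $f$ of prime level.
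\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When one of three modular forms is replaced by an Eisenstein series, their triple-product $L$-function breaks into two Rankin--Selberg factors, and the diagonal class should turn into a Beilinson--Flach class. A second replacement should lead to Kato's class, and Heegner classes should similarly turn into elliptic units. This analogy organizes the survey \cite{BCDDPR}. As Loeffler and Rivero observe \cite{LR}, its naive reading fails: the cycles extend to the compactified modular curves, so their projections to an Eisenstein eigenspace vanish. We prove that the analogy becomes an exact identity once the cycle classes are taken with compact supports, and we then use this identity to compute the usual classes at Eisenstein points of cuspidal families.

Earlier comparisons pass through $p$-adic $L$-functions. One places the Eisenstein series in a cuspidal family or in a congruence, computes the regulators of the two classes, and concludes from the injectivity of a regulator. This is the approach of \cite{LR} at critical slope, of Rivero--Rotger \cite{RR} for congruences, and of Bertolini--Darmon--Venerucci \cite{BDV}, Alonso--Omil-Pazos--Rivero \cite{AOR} and Polo--Rivero \cite{PR} in weight one. In the weight-one results on diagonal and Heegner classes, injectivity is an assumption. Both \cite[Theorem~1.1]{AOR} and \cite[Theorems~C and~D]{PR} require a Selmer module of rank one and a nonzero regulator, and the latter also assume regular specialization and a compatibility of local conditions.

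Our starting point is instead the Eisenstein descent of Mazur \cite{Ma77,Ma79} and Gross \cite{Gr}, in which a Heegner divisor is studied by evaluating a modular unit on it. We carry out this descent along the ordinary tower and for cycles of positive dimension. The related use of Siegel units to recover cyclotomic units from modular curves is due to Fukaya, Kato and Sharifi; see \cite{FK,Sh}. The construction of Euler systems from Eisenstein and theta classes is developed in \cite{BS} and in the work of Sangiovanni Vincentelli and Skinner described there.

\subsection{The Eisenstein components}

Let $p\geq5$, let $\cO$ be the ring of integers of a finite extension $L/\Q_p$, and put $\Lambda=\cO[[\Z_p^\times]]$. The ordinary cohomology of the tower of level $Np^\infty$ has three versions,
\[
 \T_c\twoheadrightarrow\T_X\hookrightarrow\T_Y,
\]
formed with compact supports on the open curves, with the compactified curves, and with the open curves. Let $\bchi=(\chi_1,\chi_2)$ be an ordered pair of primitive Dirichlet characters whose conductors are prime to $p$ and have product $N$. Pairing with Siegel units gives a Galois-equivariant functional
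\[
 \lambda_\bchi:\T_c\longrightarrow\E_\bchi,
\]
where $\E_\bchi$ is free of rank one over $\Lambda$. The Hecke operators act on it through the ordinary Eisenstein family of $\bchi$.

The diagonal cycle is finite over each of the three open curves. Its class therefore has a lift $\kappa$ with coefficients in the self-dual twist of $\T_c\hot\T_c\hot\T_Y$. Similarly, the big Heegner class has a lift $\mathfrak X$ with coefficients in the self-dual twist of $\T_c$. Write $\BF_\bchi$ and $\BK_{\bchi,\bpsi}$ for the three-variable Beilinson--Flach and Beilinson--Kato classes, and $\mathfrak u_\bchi$ for the two-variable class of elliptic units. They are formed with the same tame data as the cycles; see Sections~\ref{sec:diagonal} and~\ref{sec:heegner}.

\begin{thmA}
In integral $\Lambda$-adic cohomology, one has
\[
 (\lambda_\bchi\otimes1\otimes1)\,\kappa=\pm\BF_\bchi,\qquad
 (1\otimes\lambda_\bpsi\otimes1)\,\BF_\bchi=\pm\BK_{\bchi,\bpsi},\qquad
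 \lambda_\bchi(\mathfrak X)=\pm\mathfrak u_\bchi.
\]
\end{thmA}

Here and below, the signs depend only on the conventions for K\"unneth and Gysin maps. There is no condition on residual representations or exceptional zeros, and $p$ may be split, inert or ramified in the field of complex multiplication.

\subsection{Eisenstein congruences}

The usual diagonal and Heegner classes are the images of $\kappa$ and $\mathfrak X$ under $\T_c\to\T_X$. The kernel of this map is spanned by loops around the cusps, on which $\lambda_\bchi$ computes orders of Siegel units. These orders are controlled by the Kubota--Leopoldt element $\xi_\bchi\in\Lambda$ of the character $\chi_2\chi_1^{-1}$, normalized in \eqref{eq:xi}.

\begin{thmB}
Modulo $\xi_\bchi$, the functional $\lambda_\bchi$ factors through $\T_X$. It carries the usual diagonal and Heegner classes to the reductions of $\pm\BF_\bchi$ and $\pm\mathfrak u_\bchi$ modulo $\xi_\bchi$.
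\end{thmB}

This is an unconditional $\Lambda$-adic counterpart of the congruence in \cite[Theorem~1.2]{RR}. Eisenstein quotients of $\T_X$ are familiar from \cite{Oh,FK}; what we use is their explicit description by units. Proposition~\ref{prop:image} shows that $\lambda_\bchi$ is primitive, up to the smoothing factor of the Siegel units.

\subsection{Irregular Eisenstein series of weight one}

Suppose that $\chi_1\chi_2$ is odd and $\chi_1(p)=\chi_2(p)$, and let $f$ be the $p$-stabilization of $E_1(\chi_1,\chi_2)$. By \cite{BDP}, a unique cuspidal family passes through $f$. Let $V_f$ be the fibre at $f$ of its realization in $\T_X$. Two Eisenstein families also pass through $f$, one for each ordering of the characters, and both of their Kubota--Leopoldt elements vanish in weight one. We obtain functionals $\lambda_i:V_f\to L(\chi_i)$ for $i=1,2$, and corresponding weight-one specializations $\BF_i$ and $\mathfrak u_i$. For a second irregular series $h$ we obtain in the same way four classes $\BK_{ij}$.

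\begin{thmC}
The map $(\lambda_1,\lambda_2):V_f\to L(\chi_1)\oplus L(\chi_2)$ is an isomorphism. If $v_{f,1},v_{f,2}$ is the dual basis, the specialized diagonal and Heegner classes are
\begin{gather*}
 \kappa(f)=\pm\sum_{i}v_{f,i}\otimes\BF_i,\qquad
 \kappa(f,h)=\pm\sum_{i,j}v_{f,i}\otimes v_{h,j}\otimes\BK_{ij},\\
 \mathfrak X(f)=\pm\sum_{i}v_{f,i}\otimes\mathfrak u_i.
\end{gather*}
\end{thmC}

The remaining variables range over all of ordinary cohomology, so the formulas may be projected to any Hida families. They give the comparisons of \cite[Theorem~1.1]{AOR} and \cite[Theorems~C and~D]{PR} in an unconditional form, for the normalizations fixed below. They involve no unknown period, and they do not depend on the order of the two specializations. The $p$-adic $L$-functions used as weights in those papers have also disappeared; Remark~\ref{rem:weights} explains why. The splitting of $V_f$ was known in the cases treated in \cite[Proposition~2.2]{BDV} and \cite[Theorem~1.5]{SW}.

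\subsection{Selmer groups of rank one}

The same descent applies on a single modular curve. There it identifies the reduction of a diagonal cycle modulo Mazur's Eisenstein ideal with one of the classes of Flach \cite{Fl}, whose ramification is known. This detects the cycle without any information on $L$-values.

Let $B/\Q$ be a semistable elliptic curve of conductor $M$, chosen in its isogeny class to have an optimal parametrization $\phi:X_0(M)\to B$. Put $W=\operatorname{Sym}^2(T_pB)(-1)$.

\begin{thmD}
Let $p\geq5$ be a prime such that $p\nmid M\deg\phi$ and $G_\Q\to\operatorname{Aut}B[p]$ is surjective. Let $q\nmid M$ be a prime with
\[
 q\equiv1\pmod p,\qquad a_q(B)\not\equiv\pm2\pmod p.
\]
Let $f$ be any newform in $S_2(\Gamma_0(q),\cO)$ with $a_\ell(f)\equiv1+\ell$ modulo the maximal ideal for all primes $\ell\neq q$. Then
\[
 \dim_LH^1_{\mathrm f}(\Q,V_f\otimes W)=1,
\]
and this space is spanned by the Abel--Jacobi class attached to the curve $X_0(Mq)\to X_0(q)\times B\times B$.
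\end{thmD}

For a given $B$, all large $p$ are allowed, and for each of them the primes $q$ have positive density. A form $f$ exists for every such $q$ by \cite{Ma77}. For example, one may take $B=X_0(14)$, $p=5$ and $q=11$, since $a_{11}(B)=0$. A different nonvanishing criterion for diagonal cycles, which also uses a prime of bad reduction, is given in \cite{SS}.

\subsection{Organization of the article}

Section~\ref{sec:prelim} sets up the modular towers and proves the projection formula used throughout. Section~\ref{sec:functional} constructs $\lambda_\bchi$, computes it on the boundary and proves its nonvanishing. Theorem~A is proved in Sections~\ref{sec:diagonal} and~\ref{sec:heegner}, and Section~\ref{sec:specialization} deduces Corollary~B and Theorem~C. Section~\ref{sec:selmer} proves Theorem~D.

Some related comparisons are not treated here. Our argument needs one factor without compact supports, so it does not give the further passage from Kato classes to circular units studied in \cite[Corollary~B]{PR}. We do not consider critical-slope points, nor do we compute the local factors that relate different choices of tame data.

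\section{Preliminaries}\label{sec:prelim}

We first fix the conventions for the modular tower, and then describe Gysin maps with partial compact supports.

Fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$, and put $\zeta_n=e^{2\pi i/n}$. We assume that $L$ contains the values of all Dirichlet characters considered, and we regard these as Galois characters through the action on the $\zeta_n$. Let $\varpi$ be a uniformizer of $\cO$ and $\varepsilon$ the $p$-adic cyclotomic character. For $r\geq1$, put $F_r=\Q(\mu_{p^r})$ and $\Lambda_r=\cO[(\Z/p^r)^\times]$. Group elements of $\Lambda$ and $\Lambda_r$ are written $[a]$, and weight $k$ is the specialization $[a]\mapsto a^{k-2}$. A bar over a variety denotes base change to $\overline\Q$.

\subsection{Modular curves}

For $p\nmid N$, let $Y_r=Y_1(Np^r)$ be the curve over $\Q$ classifying triples $(E,t,P)$, where $t$ and $P$ have exact orders $N$ and $p^r$. Let $X_r$ be its compactification. We denote a point and its image in a quotient of $E$ by the same letter. Define
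\begin{gather*}
 \pi(E,t,P)=(E,t,pP),\qquad \langle d\rangle(E,t,P)=(E,t,dP),\qquad
 U(E,t,P)=\sum_C(E/C,t,P),\\
 w_r(E,t,P)=(E/\langle P\rangle,t,Q),\quad\text{where } e_{p^r}(P,Q)=\zeta_{p^r}.
\end{gather*}
Here $\pi$ maps $Y_{r+1}$ to $Y_r$, the sum runs over the subgroups of order $p$ not contained in $\langle P\rangle$, and $e_n$ is the Weil pairing. Correspondences act covariantly on cohomology, and $U^*$ denotes the transpose of $U$. With this convention, $U$ commutes with $\pi_*$.

\begin{lemma}\label{lem:trace}
Let $pP'=P$. The point $\pi w_{r+1}(E,t,P')$ depends only on $(E,t,P)$ and $\langle P'\rangle$. As $\langle P'\rangle$ runs over the $p$ cyclic subgroups of order $p^{r+1}$ containing $P$, it runs over the terms of $Uw_r(E,t,P)$.
\end{lemma}

\begin{proof}
If $e_{p^{r+1}}(P',Q')=\zeta_{p^{r+1}}$, then $Q=pQ'$ satisfies $e_{p^r}(P,Q)=\zeta_{p^r}$, and the point in question is $(E/\langle P'\rangle,t,Q)$. The groups $\langle P'\rangle/\langle P\rangle$ are exactly the subgroups of order $p$ of $E/\langle P\rangle$ not contained in $\langle Q\rangle$.
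\end{proof}

\subsection{Ordinary cohomology and the self-dual twist}\label{subsec:twist}

Let $e=\lim U^{n!}$, and put
\[
 T_{c,r}=eH^1_c(\overline Y_r,\cO(1)),\qquad
 T_{X,r}=eH^1(\overline X_r,\cO(1)),\qquad
 T_{Y,r}=eH^1(\overline Y_r,\cO(1)).
\]
Their inverse limits under $\pi_*$ are $\T_c$, $\T_X$ and $\T_Y$, on which $[d]\in\Lambda$ acts by $\langle d\rangle$. Poincar\'e duality identifies $H^1_c(\overline Y_r,\cO(1))$ with $H_1(Y_r(\mathbb C),\cO)$. Thus $T_{c,r}\to T_{X,r}$ is surjective, and its kernel is the ordinary part of the span of the loops around the cusps. From Hida theory \cite{Hi,Em} we use that $\T_c\to T_{c,r}$ is surjective, and that $\T_X$ is free of finite rank over $\cO[[1+p\Z_p]]$.

Let $s:G_{F_1}\to1+p\Z_p$ be the square root of $\varepsilon$. For a $\Lambda$-module $D$ with Galois action, $D^\dagger$ denotes $D$ with $\sigma\in G_{F_1}$ acting by $[s(\sigma)]^{-1}\sigma$. Geometrically, let $Y_r^\dagger$ be the form of $Y_r$ over $F_1$ whose Galois action is
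\[
 \sigma*(E,t,P)=(\sigma E,\sigma t,s(\sigma)^{-1}\sigma P).
\]
It becomes $Y_r$ over $F_r$, and its ordinary cohomology groups are $T_{c,r}^\dagger$ and $T_{Y,r}^\dagger$. Both $\pi$ and $U$ are defined on these forms. So is $w_r$, since $s^2=\varepsilon$ implies that $s(\sigma)^{-1}\sigma$ preserves the condition $e_{p^r}(P,Q)=\zeta_{p^r}$.

The next lemma allows us to check identities after removing the twist.

\begin{lemma}\label{lem:shapiro}
Let $k\supset F_1$ be a number field, let $G_k$ act on $\Lambda_r$ through $[s]$, and let $D$ be a finitely generated $\cO$-module with continuous $G_k$-action. Then restriction
\[
 H^1(k,\Lambda_r\otimes D)\longrightarrow\Lambda_r\otimes H^1(kF_r,D)
\]
is injective.
\end{lemma}

\begin{proof}
The group $\Gal(kF_r/k)$ permutes the basis of $\Lambda_r$ freely, so $\Lambda_r\otimes D$ is a sum of modules induced from $G_{kF_r}$. Shapiro's isomorphism is restriction followed by taking the coefficients at a set of orbit representatives.
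\end{proof}

\subsection{Gysin maps and the pairing with units}\label{subsec:gysin}

Let $F$ be a number field. For a smooth curve $C/F$, put $K(C)=R\Gamma_c(\overline C,\cO(1))[1]$. Statements about complexes are understood modulo $p^n$, in the derived category of $G_F$-modules, followed by passage to the limit in cohomology.

Let $C_1,\dots,C_m$ be smooth curves and $Z$, $S$ smooth varieties over $F$. Consider a morphism
\[
 (j_1,\dots,j_m,j):S\longrightarrow C_1\times\dots\times C_m\times Z
 \qquad\text{with $j$ proper.}
\]
Its image remains closed when the $C_i$ are compactified. Cohomology with supports in this image therefore maps to the cohomology of the partial compactification, with coefficients extended by zero. Combined with the K\"unneth formula, this gives a Gysin map
\[
 (j_1,\dots,j_m,j)_*:H^*(S,\cO)\longrightarrow
 H^*\bigl(F,K(C_1)\otimes\dots\otimes K(C_m)\otimes R\Gamma(\overline Z,\cO)\bigr).
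\]
We suppress the shift of degree and the Tate twist, and we allow twists of the coefficients by characters of $G_F$.

Let $\eta$ be a character of $G_F$ and $u\in H^1(C_1,\cO(\eta)(1))$. Cup product with $u$, followed by the trace, is a morphism $\ell_u:K(C_1)\to\cO(\eta)(1)$. In degree zero it induces the Poincar\'e pairing $\langle\,\cdot\,,u\rangle$ on $H^1_c(\overline C_1,\cO(1))$.

\begin{lemma}\label{lem:descent}
Let $e_1$ be an idempotent endomorphism of $K(C_1)$ such that $\ell_ue_1=\ell_u$ and $e_1K(C_1)$ is concentrated in degree zero. For every cohomology class $y$ on $S$,
\[
 (\langle\,\cdot\,,u\rangle\otimes1)\bigl(e_1(j_1,\dots,j_m,j)_*y\bigr)
 =\pm(j_2,\dots,j_m,j)_*(y\cup j_1^*u).
\]
\end{lemma}

\begin{proof}
A morphism in the derived category between two objects concentrated in degree zero is determined by its effect on cohomology. Hence $\ell_u=\ell_ue_1=\langle\,\cdot\,,u\rangle\circ e_1$, and the left-hand side equals $(\ell_u\otimes1)(j_1,\dots,j_m,j)_*y$. By the projection formula, the cup product of $(j_1,\dots,j_m,j)_*y$ with $u$ is $(j_1,\dots,j_m,j)_*(y\cup j_1^*u)$. Gysin and trace maps are both induced by the adjunctions $Rg_!g^!\to\mathrm{id}$, which are compatible with composition. The trace along $C_1$ therefore carries the last class to the right-hand side.
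\end{proof}

The ordinary projector is an idempotent of the required kind. Indeed, modulo $p^n$ the complex $K(Y_r)$ has finite total cohomology, and an endomorphism which vanishes on cohomology is nilpotent. Hence $U$ generates a finite ring of endomorphisms and $e$ is defined on $K(Y_r)$. Both projections of the correspondence $U$ have degree $p$, so $U$ acts by $p$ on $H^2_c(\overline Y_r)$ and on $H^0(\overline Y_r)$. It follows that
\begin{equation}\label{eq:concentrated}
 eK(Y_r)=T_{c,r},\qquad eR\Gamma(\overline Y_r,\cO(1))[1]=T_{Y,r},
\end{equation}
and similarly for $Y_r^\dagger$. Finally, $\ell_uU=\ell_{U^*u}$. Thus $\ell_ue=\ell_u$ whenever $u$ is an eigenvector of $U^*$ with unit eigenvalue.

\section{Siegel units and the Eisenstein functional}\label{sec:functional}

Siegel units are compatible under norms, whereas a functional on $\T_c$ requires units compatible under pullback. We obtain these by applying $w_r$. We then study the resulting functional through the expansions of the units at the cusps: their orders give its values on the boundary, and their first coefficients give its nonvanishing.

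Fix $\bchi=(\chi_1,\chi_2)$, with conductors $N_1$ and $N_2$ prime to $p$. Put $N=N_1N_2$ and $\alpha=\chi_1(p)$, and let $\chi$ be the primitive character attached to $\chi_2\chi_1^{-1}$. In this section we impose no condition on parities or on $\chi(p)$.

\subsection{The units}

Fix $c>1$ prime to $6pN$, and let $\theta_E={}_c\theta_E$ be the unit on $E\smallsetminus E[c]$ of \cite[Proposition~1.3]{Ka}. We write units additively. The formation of $\theta_E$ commutes with base change, and for an isogeny $\varphi:E\to E'$ of degree prime to $c$,
\begin{equation}\label{eq:distribution}
 \sum_{\varphi(z)=z'}\theta_E(z)=\theta_{E'}(z').
\end{equation}

Given $(E,t)$, define $\Phi=\Phi_t:E[N]\to\cO$ as follows. If $N_2z\notin\langle t\rangle$, put $\Phi(z)=0$. Otherwise, put
\[
 \Phi(z)=\chi_1^{-1}(b)\chi_2(m),\qquad\text{where }N_2z=bN_2t\text{ and }e_N(z,t)=\zeta_{N_2}^m,
\]
the characters being extended by zero. For $d$ prime to $N$, an isogeny $\varphi$ of degree prime to $N$, and $\sigma\in G_\Q$, the definition gives
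\begin{equation}\label{eq:Phi}
\begin{aligned}
 \Phi_t(dz)&=\chi(d)\Phi_t(z),&\qquad \Phi_{dt}(z)&=\chi_1\chi_2(d)\Phi_t(z),\\
 \Phi_{\varphi t}(\varphi z)&=\chi_2(\deg\varphi)\Phi_t(z),&\qquad
 \Phi_{\sigma t}(\sigma z)&=\chi_2(\sigma)\Phi_t(z).
\end{aligned}
\end{equation}

For $a\in(\Z/p^r)^\times$, consider the following $\cO$-linear combinations of units on $\overline Y_r$:
\begin{align*}
 g_a(E,t,P)&=\sum_{z\in E[N]}\Phi(z)\,\theta_E(p^{-r}z+aP),\\
 G_a(E,t,P)&=\sum_{z\in E[N]}\Phi(z)\sum_{e_{p^r}(Q,P)=\zeta_{p^r}^a}\theta_E(p^{-r}z+Q).
\end{align*}
Here $p^{-r}z$ is taken in $E[N]$. By \eqref{eq:Phi}, $\Phi$ is a section of $\cO(\chi_2)$ on the finite \'etale cover $E[N]\to Y_r$. Multiplying it by the Kummer class of the unit on this cover and taking the trace, we regard $g_a$ and $G_a$ also as classes in $H^1(Y_{r,F_r},\cO(\chi_2)(1))$. The following identities come from identities of units on such covers, so they hold in both senses.

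\begin{lemma}\label{lem:units}
We have
\[
 \text{\textup{(i)}}\ \ \pi^*G_a=\sum_{\tilde a}G_{\tilde a},\qquad
 \text{\textup{(ii)}}\ \ U^*G_a=\alpha G_a,\qquad
 \text{\textup{(iii)}}\ \ w_r^*G_a=\alpha^rg_a,
\]
where $\tilde a$ runs over the lifts of $a$ to $(\Z/p^{r+1})^\times$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:distribution} for multiplication by $p$, since $e_{p^r}(pQ',pP')=e_{p^{r+1}}(Q',P')^p$.

For (ii), let $\varphi:E\to E/C$ be one of the isogenies defining $U$. The preimage of $(E/C)[p^r]$ consists of the points $Q$ with $p^rQ\in C$, and for these $e_{p^r}(\varphi Q,\varphi P)=e_{p^r}(pQ,P)$. Conversely, if $Q\in E[p^{r+1}]$ and $e_{p^r}(pQ,P)=\zeta_{p^r}^a$, then $p^rQ$ generates exactly one of the groups $C$. Applying \eqref{eq:distribution} first to each $\varphi$ and then to multiplication by $p$, we get
\begin{align*}
 U^*G_a&=\chi_2(p)\sum_z\Phi(z)\sum_{e_{p^r}(pQ,P)=\zeta_{p^r}^a}\theta_E(p^{-r}z+Q)\\
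 &=\chi_2(p)\sum_z\Phi(z)\sum_{e_{p^r}(Q,P)=\zeta_{p^r}^a}\theta_E(p^{1-r}z+Q)
 =\chi_2(p)\chi(p)^{-1}G_a.
\end{align*}

For (iii), let $\varphi:E\to E'=E/\langle P\rangle$, and choose $Q$ with $e_{p^r}(P,Q)=\zeta_{p^r}$. The dual isogeny satisfies $\hat\varphi^{-1}\langle P\rangle=E'[p^r]$, and $e_{p^r}(Q',\varphi Q)=e_{p^r}(\hat\varphi Q',Q)$ for $Q'\in E'[p^r]$. Thus the inner sum in $G_a(E',\varphi t,\varphi Q)$ runs over the fibre $\hat\varphi^{-1}(aP)$. Since $\hat\varphi(p^{-r}\varphi z)=z$, equation \eqref{eq:distribution} for $\hat\varphi$ gives
\[
 w_r^*G_a=\chi_2(p)^r\sum_z\Phi(z)\,\theta_E(z+aP)=\chi_2(p)^r\chi(p)^{-r}g_a.\qedhere
\]
\end{proof}

\subsection{The functional}

Let $\E_\bchi$ be $\Lambda$ with $G_\Q$ acting through $\chi_2\varepsilon[\varepsilon]$. We trivialize $\cO(1)$ by means of $(\zeta_{p^n})_n$.

\begin{definition}
The \emph{Eisenstein functional} $\lambda_\bchi:\T_c\to\E_\bchi$ is the inverse limit of the maps
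\[
 T_{c,r}\longrightarrow\Lambda_r,\qquad v\longmapsto\sum_{a\in(\Z/p^r)^\times}\langle v,G_a\rangle\,[a].
\]
\end{definition}

These maps are compatible by Lemma~\ref{lem:units}(i).

\begin{proposition}\label{prop:equivariance}
The map $\lambda_\bchi$ is $\Lambda$-linear and $G_\Q$-equivariant. It has eigenvalue $\alpha$ for $U$, character $\chi_1\chi_2$ for the tame diamond operators, and eigenvalue $\chi_1(\ell)+\chi_2(\ell)\ell[\ell]$ for $T_\ell$ when $\ell\nmid Np$.
\end{proposition}

\begin{proof}
We have $\langle d\rangle^*G_a=G_{a/d}$, which gives linearity. As units, $\sigma^{-1}G_a=\chi_2(\sigma)G_{a/\varepsilon(\sigma)}$ by \eqref{eq:Phi}. Hence
\[
 \langle\sigma v,G_a\rangle=\varepsilon(\sigma)\langle v,\sigma^{-1}G_a\rangle
 =\chi_2(\sigma)\varepsilon(\sigma)\langle v,G_{a/\varepsilon(\sigma)}\rangle,
\]
which gives equivariance. The assertions on $U$ and on the tame diamond operators follow from Lemma~\ref{lem:units}(ii) and \eqref{eq:Phi}. For $T_\ell$, use the Eichler--Shimura relation $T_\ell=\mathrm{Fr}_\ell+\ell\langle\ell\rangle_{Np^r}\mathrm{Fr}_\ell^{-1}$, where $\mathrm{Fr}_\ell$ is arithmetic Frobenius and $\langle\ell\rangle_{Np^r}$ multiplies both $t$ and $P$ by $\ell$.
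\end{proof}

In particular, $G_{F_1}$ acts on $\E_\bchi^\dagger$ through $\chi_2\varepsilon[s]$, so Lemma~\ref{lem:shapiro} applies to its quotient at level $r$.

\subsection{The boundary}

Let $\xi_\bchi\in\Lambda$ be the Kubota--Leopoldt element whose value at $a\mapsto\rho(a)a^{k-2}$ is
\begin{equation}\label{eq:xi}
 -\bigl(c^2-(\chi\rho)^{-1}(c)\,c^{2-k}\bigr)L^{(p)}(\chi\rho,1-k),
\end{equation}
for $k\geq1$ and $\rho$ of finite order. The superscript indicates that the Euler factor at $p$ is removed; see \cite[Chapter~12]{Wa}.

Let $B_2$ be the periodic Bernoulli function, and put $\mathsf B(y)=\frac12(c^2B_2(y)-B_2(cy))$. For $m\mid N$, the rule
\[
 \beta_m(y\bmod mp^n)=mp^n\,\mathsf B(y/mp^n)\qquad(n\geq0)
\]
defines a $\Z_p$-valued measure on $\Z/m\times\Z_p$. If the conductor of $\chi$ divides $m$, then
\begin{equation}\label{eq:bernoulli}
 \int_{(\Z/m)^\times\times\Z_p^\times}\chi(y_m)[y_p]\,d\beta_m
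 =\xi_\bchi\prod_{\ell\mid m}\bigl(1-\chi(\ell)\ell[\ell]\bigr).
\end{equation}
Indeed, the two sides agree at every character of finite order, by \eqref{eq:xi} with $k=2$.

\begin{proposition}\label{prop:boundary}
The functional $\lambda_\bchi$ maps the kernel of $\T_c\to\T_X$ into $\xi_\bchi\Lambda$.
\end{proposition}

\begin{proof}
A loop around a cusp pairs with a unit to give, up to sign, the order of the unit there. By Lemma~\ref{lem:units}(iii) and compactness, it suffices to show that $\sum_a\ord(g_a)[a]\in\xi_\bchi\Lambda_r$ at every cusp of every $X_r$.

Represent the cusp by $(\mathrm{Tate}(q),t,P)$, with local parameter $q^{1/h}$. For a torsion point $z$, let $v(z)\in\Q/\Z$ be its $q$-adic valuation. The product expansion of $\theta$ \cite[\S1]{Ka} gives $\ord\theta(z)=h\,\mathsf B(v(z))$. Write $v(P)=u/p^n$ with $p\nmid u$ and $0\leq n\leq r$; then $p^n\mid h$. For $y\in\Z/N$ and $\Omega\subset\Z_p$ compact open, put
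\[
 \overline\Phi(y)=\sum_{Nv(z)=y}\Phi(z),\qquad
 \mu(\Omega)=\int_{\Z/N\times\Omega}\overline\Phi(y_N)\,d\beta_N.
\]
By \eqref{eq:Phi}, $\overline\Phi(dy)=\chi(d)\overline\Phi(y)$ for $d$ prime to $N$. The valuation of $p^{-r}z+aP$ is $y/Np^n$, where $y\equiv p^{n-r}Nv(z)\pmod N$ and $y\equiv Nua\pmod{p^n}$. Therefore
\[
 \ord(g_a)=\frac h{Np^n}\,\chi(p)^{r-n}\,\mu(Nua+p^n\Z_p),
\]
and the factor in front of $\mu$ lies in $\cO$.

Let $\mu^\times\in\Lambda$ be the restriction of $\mu$ to $\Z_p^\times$. If $n\geq1$, then in $\Lambda_r$
\[
 \sum_a\mu(Nua+p^n\Z_p)[a]=[Nu]^{-1}\Bigl(\sum_{a\equiv1\bmod p^n}[a]\Bigr)\mu^\times.
\]
If $n=0$, the relation $\mu(p\Z_p)=p\chi(p)\mu(\Z_p)$ shows that the same sum is $(1-p\chi(p))^{-1}(\sum_a[a])\mu^\times$. In both cases it is a multiple of $\mu^\times$.

It remains to see that $\xi_\bchi$ divides $\mu^\times$. Decompose $\Z/N$ according to $d=\gcd(y,N)$. Homogeneity forces $\overline\Phi(d)=0$ unless the conductor of $\chi$ divides $N/d$. Moreover, $\beta_N(dy)=d\beta_{N/d}(y)$. Hence \eqref{eq:bernoulli} gives
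\[
 \mu^\times=\xi_\bchi\sum_{d\mid N}\overline\Phi(d)\,d\,[d]\prod_{\ell\mid N/d}\bigl(1-\chi(\ell)\ell[\ell]\bigr).\qedhere
\]
\end{proof}

\subsection{Nonvanishing}

At a zero of $\xi_\bchi$, the orders of the units no longer detect the functional. We use the next term of their expansions.

\begin{proposition}\label{prop:image}
Let $\nu:\Z_p^\times\to\cO^\times$ be a continuous character with $\chi\nu(-1)=1$. The image of $\nu\circ\lambda_\bchi:\T_c\to\cO$ contains $c^2-(\chi\nu)^{-1}(c)$.
\end{proposition}

\begin{proof}
Suppose that the image is contained in $\varpi^n\cO$. We must show that $\varpi^n$ divides $c^2-(\chi\nu)^{-1}(c)$. Choose $r$ such that $\nu$ modulo $\varpi^n$ factors through $(\Z/p^r)^\times$, and let $\mathcal U$ be the group of units on $\overline Y_r$.

The map $\T_c\to T_{c,r}$ is surjective, and $\langle ev,G_a\rangle=\langle v,G_a\rangle$. Thus $\sum_a\nu(a)G_a$ pairs to zero modulo $\varpi^n$ with all of $H^1_c(\overline Y_r,\cO(1))$. By Poincar\'e duality and the injectivity of the Kummer map, it vanishes in $\mathcal U\otimes\cO/\varpi^n$. Lemma~\ref{lem:units}(iii) then gives
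\begin{equation}\label{eq:vanishing}
 \sum_a\nu(a)g_a=0\qquad\text{in }\mathcal U\otimes\cO/\varpi^n.
\end{equation}

Put $x=q^{1/p^r}$, and expand $u\in\mathcal U$ at $(\mathrm{Tate}(q),\zeta_N,x)$ as
\[
 \gamma x^i\bigl(1+\partial(u)x+\cdots\bigr).
\]
By Tate uniformization, the series in parentheses converges and has no zeros on the open $p$-adic unit disc. Its Newton polygon shows that its coefficients are integral. Hence $\partial:\mathcal U\to\overline\Z_p$ is a homomorphism, and we may apply it to \eqref{eq:vanishing}.

At this cusp $\Phi$ is supported on the points $q^{m/N_2}\zeta_N^b$, where its value is $\chi_1^{-1}(b)\chi_2(m)$ up to a fixed sign. Apply \eqref{eq:distribution} to the isogeny $\mathrm{Tate}(q)\to\mathrm{Tate}(q^{N_2})$ given by the $N_2$-th power, and put $y=p^rm+N_2a$. Up to a factor in $\cO^\times$, the sum in \eqref{eq:vanishing} becomes
\[
 \sum_{y\in(\Z/N_2p^r)^\times}\ \sum_{b\in(\Z/N_1)^\times}
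 \chi_2\nu(y)\,\chi_1^{-1}(b)\,\theta_{\mathrm{Tate}(q^{N_2})}(x^y\zeta_{N_1}^b).
\]
Up to a monomial, $\theta_{\mathrm{Tate}(q)}(z)$ is the function $\Theta(z)^{c^2}/\Theta(z^c)$, where
\[
 \Theta(z)=\prod_{i\geq0}(1-q^iz)\prod_{i\geq1}(1-q^iz^{-1}).
\]
Since $q^{N_2}=x^{N_2p^r}$, the first normalized coefficient of $\theta(x^y\zeta)$ is $c^2\delta(y,\zeta)-\delta(cy,\zeta^c)$. Here $\delta(y,\zeta)=-\zeta^{\pm1}$ if $y\equiv\pm1\pmod{N_2p^r}$, and $\delta(y,\zeta)=0$ otherwise. The parity assumption makes the contributions of the two signs equal, so \eqref{eq:vanishing} yields
\[
 2\bigl(c^2-(\chi\nu)^{-1}(c)\bigr)\sum_b\chi_1^{-1}(b)\zeta_{N_1}^b\equiv0\pmod{\varpi^n}.
\]
The Gauss sum is a $p$-adic unit, because $\chi_1$ is primitive of conductor prime to $p$.
\end{proof}

\section{Diagonal cycles, Beilinson--Flach classes and Kato classes}\label{sec:diagonal}

In this section we lift the diagonal class to compact supports and prove the first two identities of Theorem~A. All three classes will be pushed forward from the same curve, on which we place no unit, one unit or two units.

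\subsection{The diagonal class}

Fix three tame levels prime to $p$, which we omit from the notation for the three towers. A \emph{tame datum} consists of a fine modular curve $\mathcal Y/\Q$ of level prime to $p$, with universal curve $E$, together with isogenies $E\to E_i$ of degree prime to $p$ and sections $t_i$ of $E_i$, for $i=1,2,3$, whose exact orders are the three tame levels. The basic example is $\mathcal Y=Y_1(N)$ with $E_i=E$. Other choices account for the degeneracy maps attached to test vectors.

Let $S_r$ be the curve over $F_r$ classifying a point of $\mathcal Y$ together with points $P_1,P_2,P_3\in E[p^r]$ such that
\[
 P_1+P_2+P_3=0,\qquad e_{p^r}(P_1,P_2)=\zeta_{p^r}.
\]
It has three finite maps $\iota_i=(E_i,t_i,P_i)$ to the curves $Y_r$, and we put $j_i=w_r\iota_i$. The action $P_i\mapsto s(\sigma)^{-1}\sigma P_i$ descends $S_r$ to $F_1$, and $\iota_i$ and $j_i$ descend to maps into $Y_r^\dagger$.

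Since $j_3$ is proper, we may apply \S\ref{subsec:gysin} with $m=2$ and with the third curve as $Z$. Let $e$ also denote the product of the ordinary projectors on all factors. By \eqref{eq:concentrated}, we obtain
\[
 \kappa_r=(U\otimes U\otimes U)^{-r}e\,(j_1,j_2,j_3)_*1
 \in H^1\bigl(F_1,T_{c,r}^\dagger\otimes T_{c,r}^\dagger\otimes T_{Y,r}^\dagger(-1)\bigr).
\]
The trace relation for these cycles is that of Darmon--Rotger \cite{DR}. We include a proof, since we need it with supports.

\begin{lemma}
We have $\pi_*\kappa_{r+1}=\kappa_r$.
\end{lemma}

\begin{proof}
Multiplication by $p$ defines a finite \'etale map $S_{r+1}\to S_r$. Its fibres are torsors under the group of matrices $1+p^rA$, with $A\in\End(E[p])$ of trace zero, so they have $p^3$ elements. To a point $(P_i')$ of a fibre, attach the triple of subgroups $(\langle P_i'\rangle)$. There are $p^3$ possible triples. If $1+p^rA$ fixes a triple, then $A$ preserves three distinct lines of $E[p]$. It is then scalar, and hence zero. Thus every triple occurs exactly once.

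By Lemma~\ref{lem:trace}, this identifies $S_{r+1}$, with its maps $\pi j_i$, with the pullback to $S_r$ of the correspondence $U\times U\times U$. Base change for Gysin maps gives
\[
 \pi_*(j_1,j_2,j_3)_*1_{S_{r+1}}=(U\otimes U\otimes U)(j_1,j_2,j_3)_*1_{S_r}.\qedhere
\]
\end{proof}

We define
\[
 \kappa=(\kappa_r)_r\in H^1\bigl(F_1,\T_c^\dagger\hot\T_c^\dagger\hot\T_Y^\dagger(-1)\bigr).
\]
Its image with coefficients in $\T_X\hot\T_X\hot\T_Y$ is the restriction of the $\Lambda$-adic Abel--Jacobi class of the compactified cycles.

\subsection{Comparison of classes}

Suppose that the first tame level is that of $\bchi$. When a second pair $\bpsi=(\psi_1,\psi_2)$ occurs, suppose that the second tame level is that of $\bpsi$, and write $g'_b$, $G'_b$ for its units. For $a,b\in(\Z/p^r)^\times$, the Beilinson--Flach and Beilinson--Kato elements of level $r$ are
\begin{align*}
 \BF_{a,r}&=(U\otimes U)^{-r}e\,(j_2,j_3)_*(\iota_1^*g_a)
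 &&\in H^1\bigl(F_r,T_{c,r}\otimes T_{Y,r}(\chi_2)\bigr),\\
 \BK_{a,b,r}&=U^{-r}e\,j_{3*}(\iota_1^*g_a\cup\iota_2^*g'_b)
 &&\in H^1\bigl(F_r,T_{Y,r}(\chi_2\psi_2)(1)\bigr).
\end{align*}

\begin{theorem}\label{thm:diagonal}
There are unique classes
\[
 \BF_\bchi\in H^1\bigl(F_1,\E_\bchi^\dagger\hot\T_c^\dagger\hot\T_Y^\dagger(-1)\bigr),\qquad
 \BK_{\bchi,\bpsi}\in H^1\bigl(F_1,\E_\bchi^\dagger\hot\E_\bpsi^\dagger\hot\T_Y^\dagger(-1)\bigr)
\]
whose images at level $r$ restrict over $F_r$ to $\sum_a[a]\otimes\BF_{a,r}$ and $\sum_{a,b}[a]\otimes[b]\otimes\BK_{a,b,r}$, for every $r$. They satisfy
\[
 (\lambda_\bchi\otimes1\otimes1)\,\kappa=\pm\BF_\bchi,\qquad
 (1\otimes\lambda_\bpsi\otimes1)\,\BF_\bchi=\pm\BK_{\bchi,\bpsi}.
\]
\end{theorem}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:shapiro}. It therefore suffices to show that the left-hand sides have the stated restrictions, up to a fixed sign.

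Over $F_r$ the twists are trivial. By Lemma~\ref{lem:units}(ii), we may apply Lemma~\ref{lem:descent} with $u=G_a$ and $y=1$, and the operator $U^{-r}$ on the first factor contributes $\alpha^{-r}$. Hence
\[
 (\langle\,\cdot\,,G_a\rangle\otimes1\otimes1)\,\kappa_r
 =\pm\alpha^{-r}(U\otimes U)^{-r}e\,(j_2,j_3)_*(j_1^*G_a).
\]
Lemma~\ref{lem:units}(iii) gives $j_1^*G_a=\iota_1^*w_r^*G_a=\alpha^r\iota_1^*g_a$, so this class is $\pm\BF_{a,r}$. Multiplying by $[a]$ and summing proves the first identity.

For the second, apply Lemma~\ref{lem:descent} to $(j_2,j_3)$, with $u=G'_b$ and $y=\iota_1^*g_a$. In the same way we obtain
\[
 (\langle\,\cdot\,,G'_b\rangle\otimes1)\,\BF_{a,r}
 =\pm\psi_1(p)^{-r}U^{-r}e\,j_{3*}(\iota_1^*g_a\cup j_2^*G'_b)=\pm\BK_{a,b,r}.\qedhere
\]
\end{proof}

\begin{remark}[Comparison with the usual conventions]\label{rem:conventions}
The curves $(\iota_1,\iota_2,\iota_3)(S_r)$ are the twisted diagonal cycles of \cite{DR}, which $w_r$ transports to the tower used here; \cite{BSV} gives a sheaf-theoretic version of the construction. For the basic tame datum,
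\[
 j_2=(E/\langle P_2\rangle,t,-P_1),\qquad j_3=(E/\langle P_1+P_2\rangle,t,P_1).
\]
Together with a Siegel unit at $P_1$, this is the configuration defining the Beilinson--Flach elements of $p$-power conductor in \cite{LLZ,KLZ}. Similarly, $\BK_{a,b,r}$ is the pushforward of the symbols of \cite[\S2]{Ka}.

By Shapiro's lemma, cohomology over $F_1$ with coefficients in $\E_\bchi^\dagger\hot D$ is a sum of $p-1$ copies of the cyclotomic Iwasawa cohomology of $D(\chi_2)(1)$. Thus the weight of the Eisenstein family becomes the cyclotomic variable. Classes over $\Q$ are obtained by twisting by a power of the Teichm\"uller character and corestricting from $F_1$. These operations commute with $\lambda_\bchi$, and so does projection to Hida families in the other variables.
\end{remark}

\section{Heegner classes and elliptic units}\label{sec:heegner}

We now replace the curve $S_r$ by a CM point. The argument is the same, except that the field of definition grows in the anticyclotomic direction. The construction of the class follows Howard \cite{Ho}.

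\subsection{The Heegner class}

Let $K$ be an imaginary quadratic field and $k\supset K$ a number field. Let $A/k$ be an elliptic curve with complex multiplication by an order $\mathfrak o$ of $K$, and let $t\in A(k)$ have order $N$. We assume that $A[p]\subset A(k)$, so that $F_1\subset k$. Put $\mathfrak o_p=\mathfrak o\otimes\Z_p=\Z_p\oplus\Z_p\vartheta$, with $\vartheta$ of trace zero. The Tate module of $A$ is free of rank one over $\mathfrak o_p$, and we choose a generator $(P_r)_r$.

The group $G_k$ acts on this module through a character $\Psi:G_k\to1+p\mathfrak o_p$, with open image and norm $\varepsilon$. Hence $\Psi s^{-1}$ takes values in the elements of norm one, which form a group isomorphic to $\Z_p$, and its image is open there. Let $k_r$ be the field cut out by $\Psi s^{-1}$ modulo $p^r$. The union of these fields is the anticyclotomic $\Z_p$-extension of $k$, and $k_rF_r=k(A[p^r])$.

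Since $\sigma*(A,t,P_r)=(A,t,\Psi s^{-1}(\sigma)P_r)$, we have a point
\[
 x_r=w_r(A,t,P_r)\in Y_r^\dagger(k_r).
\]
Applying \S\ref{subsec:gysin} with $m=1$ and $S=Z=\operatorname{Spec}k_r$ gives
\[
 \mathfrak X_r=U^{-r}e\,x_{r*}1\in H^1(k_r,T_{c,r}^\dagger).
\]
For large $r$, the character $\Psi s^{-1}$ identifies $\Gal(k_{r+1}/k_r)$ with the group of elements $1+p^ri\vartheta$, for $i$ modulo $p$. As $(P_r)_r$ and $(\vartheta P_r)_r$ form a basis of the Tate module, these elements permute simply transitively the cyclic subgroups of order $p^{r+1}$ containing $P_r$. Lemma~\ref{lem:trace} gives $\operatorname{Tr}_{k_{r+1}/k_r}\pi(x_{r+1})=Ux_r$. We thus obtain
\[
 \mathfrak X=(\mathfrak X_r)_{r\gg0}\in\varprojlim_rH^1(k_r,T_{c,r}^\dagger).
\]
Its image with coefficients in $\T_X^\dagger$ is the system of Kummer classes of the ordinary projections of these points, that is, the big Heegner class of $(A,t)$.

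\subsection{Comparison of classes}

Put
\[
 \mathfrak u_{a,r}=g_a(A,t,P_r)\in H^1\bigl(k(A[p^r]),\cO(\chi_2)(1)\bigr).
\]
This is the Kummer class of $\sum_z\Phi(z)\theta_A(p^{-r}z+aP_r)$, a combination of the elliptic units of \cite[\S15]{Ka}. Write $\E_{\bchi,r}$ for the quotient of $\E_\bchi$ at level $r$.

\begin{theorem}\label{thm:heegner}
There is a unique class $\mathfrak u_\bchi\in\varprojlim_rH^1(k_r,\E_{\bchi,r}^\dagger)$ whose $r$-th term restricts over $k(A[p^r])$ to $\sum_a[a]\otimes\mathfrak u_{a,r}$ for all large $r$. It satisfies $\lambda_\bchi(\mathfrak X)=\pm\mathfrak u_\bchi$.
\end{theorem}

\begin{proof}
Over $k_rF_r$, Lemmas~\ref{lem:descent} and~\ref{lem:units} give
\[
 \langle\mathfrak X_r,G_a\rangle=\pm\alpha^{-r}x_r^*G_a=\pm\mathfrak u_{a,r}.
\]
Thus $\pm\lambda_\bchi(\mathfrak X)$ has the required restrictions, and Lemma~\ref{lem:shapiro} gives uniqueness.
\end{proof}

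This completes the proof of Theorem~A. Classes over $K$, such as those considered in \cite{Ho,JLZ,PR}, are obtained by twisting by Hecke characters and corestricting from $k$. The Heegner hypothesis plays a role only in that step, which commutes with $\lambda_\bchi$.

\section{Specialization at Eisenstein points}\label{sec:specialization}

We now pass from compact supports to the compactified curves. In general this retains one Eisenstein quotient modulo $\xi_\bchi$. At an irregular point of weight one there are two such quotients, and together they recover the whole fibre.

\subsection{Congruences}

\begin{proof}[Proof of Corollary~B]
The map $\T_c\to\T_X$ is surjective, as an inverse limit of surjections of compact modules. By Proposition~\ref{prop:boundary}, $\lambda_\bchi$ induces a map $\T_X\to\E_\bchi/\xi_\bchi\E_\bchi$. The assertion follows by reducing Theorems~\ref{thm:diagonal} and~\ref{thm:heegner} modulo $\xi_\bchi$.
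\end{proof}

\subsection{The weight-one fibre}

Assume that $\chi$ is odd and $\chi(p)=1$, and let $f$ be the $p$-stabilization of $E_1(\chi_1,\chi_2)$. Let $R=L[[X]]$ be the completed local ring of $\Lambda[1/p]$ at weight one. We let $\mathbb V_{\mathbf f}$ be the localization of $\T_X\otimes_\Lambda R$, at tame level $N$, at the eigenvalues of $f$ for $U$, the diamond operators and the $T_\ell$ with $\ell\nmid Np$. Put $V_f=\mathbb V_{\mathbf f}/X\mathbb V_{\mathbf f}$.

We use the following result of Betina--Dimitrov--Pozzi \cite[Theorem~A(i)]{BDP}: the cuspidal eigencurve whose tame level is the conductor of $\chi$ is \'etale over weight space at the $p$-stabilization of $E_1(1,\chi)$.

\begin{lemma}\label{lem:rank}
Exactly one primitive cuspidal ordinary family passes through $f$. It has tame level $N$, and $\mathbb V_{\mathbf f}$ is free of rank two over $R$.
\end{lemma}

\begin{proof}
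Consider such a family, with coefficients in the valuation ring of a finite extension of $\operatorname{Frac}R$, and let $\varrho$ be its generic Galois representation. The trace of $\varrho$ reduces to $\chi_1+\chi_2$. For $\ell\neq p$, inertia at $\ell$ acts quasi-unipotently. Its traces are therefore constants, and they equal those of $\chi_1+\chi_2$.

If the monodromy at $\ell$ were nonzero, a lift of Frobenius would satisfy $\ell(\operatorname{tr}\varrho)^2=(1+\ell)^2\det\varrho$. After reduction, a quotient of two roots of unity would equal $\ell^{\pm1}$, which is impossible. Hence $\varrho$ restricts to $\chi_1\oplus\chi_2$ on inertia at $\ell$. By local-global compatibility at classical points, the family has tame level $N$, and its twist by $\chi_1^{-1}$ has the conductor of $\chi$ as tame level.

Twisting thus identifies the primitive families through $f$ with the cuspidal families of that level through $E_1(1,\chi)$. By \'etaleness there is exactly one, and it is defined over $R$. The module $\mathbb V_{\mathbf f}$ is free, being a direct summand of $\T_X\otimes_\Lambda R$, and multiplicity one at the primitive level $N$ shows that its rank is two.
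\end{proof}

By \eqref{eq:xi}, the value of $\xi_\bchi$ in weight one is a multiple of $(1-\chi(p))L(\chi,0)=0$. The specialization of $\E_\bchi$ in weight one is $\cO(\chi_2)$. Propositions~\ref{prop:equivariance} and~\ref{prop:boundary} therefore show that $\lambda_{(\chi_1,\chi_2)}$ induces an equivariant map
\[
 \lambda_2:V_f\longrightarrow L(\chi_2).
\]
The pair $(\chi_2,\chi_1)$ has the same Hecke eigenvalues in weight one, including that of $U$, and it gives $\lambda_1:V_f\to L(\chi_1)$.

\begin{proposition}\label{prop:split}
The map $(\lambda_1,\lambda_2):V_f\to L(\chi_1)\oplus L(\chi_2)$ is an isomorphism.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:image} to both pairs, with $\nu(a)=a^{-1}$. The numbers $c^2-c\chi(c)^{\pm1}$ are nonzero because $c>1$, so both functionals are nonzero. Since $\chi_1\neq\chi_2$, the map is surjective. Both sides have dimension two by Lemma~\ref{lem:rank}.
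\end{proof}

\subsection{The specialized classes}

Let $\kappa(f)$ and $\mathfrak X(f)$ be the images of $\kappa$ and $\mathfrak X$ under $\T_c\to\T_X\to V_f$, applied to the first factor in the case of $\kappa$. If $h$ is a second irregular Eisenstein series, let $\kappa(f,h)$ be the further image under $\T_c\to V_h$ on the second factor. These are the specializations of the usual classes of the cuspidal families through $f$ and $h$. Since the maps are defined on the integral coefficient modules, no pole can occur.

Let $\BF_i$ and $\mathfrak u_i$ be the specializations in weight one of the classes attached to the ordered pair defining $\lambda_i$. Define $\BK_{ij}$ likewise, specializing both Eisenstein variables.

\begin{proof}[Proof of Theorem~C]
By Proposition~\ref{prop:split}, the identity of $V_f$ is the sum of the two equivariant projectors $v_{f,i}\otimes\lambda_i$. The specialization of Theorem~A in weight one reads
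\[
 \lambda_i\kappa(f)=\pm\BF_i,\qquad
 (\lambda_i\otimes\lambda_j)\,\kappa(f,h)=\pm\BK_{ij},\qquad
 \lambda_i\mathfrak X(f)=\pm\mathfrak u_i,
\]
with signs independent of $i$ and $j$. Summing over the projectors gives the three formulas.
\end{proof}

The same proof shows that the specialization of $\BF_\bchi$ at $h$ is the sum of two Beilinson--Kato classes, with the cyclotomic variable left free. For ordinary families, this extends the comparison of \cite[Theorem~4.2]{BDV} from CM points to all irregular Eisenstein points.

\begin{remark}[The weighted classes]\label{rem:weights}
Write one of the classes of Theorem~C as $y=c_1v_{f,1}\otimes y_1+c_2v_{f,2}\otimes y_2$, where the factors $c_i$ allow for another normalization of the Beilinson--Flach or elliptic-unit classes $y_i$. Let $\mathscr L_i$ be the regulator of $y_i$. The local conditions used in \cite{AOR,PR} say that the regulator $\mathscr L$ of $y$ equals both $c_1\mathscr L_1$ and $c_2\mathscr L_2$. Consequently,
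\[
 \mathscr L\cdot\bigl(v_{f,1}\otimes\mathscr L_2y_1+v_{f,2}\otimes\mathscr L_1y_2\bigr)=\mathscr L_1\mathscr L_2\cdot y.
\]
Together with the factorization of $\mathscr L^2$, this has the form of the weighted identities in those papers. The weights thus contribute a common factor, and the unweighted formulas of Theorem~C remain informative where that factor vanishes.
\end{remark}

\section{Eisenstein descent for a triple product}\label{sec:selmer}

We finally prove Theorem~D, whose notation and hypotheses are in force throughout this section. In particular, $f$ now has weight two and $q$ is a prime. Lemma~\ref{lem:descent} and Flach's residue computation show that the cycle is nonzero. A reduction to the adjoint Selmer group of $B$ then gives the upper bound.

\subsection{The cycle class}

Let $J=J_0(q)$, let $w$ be its Atkin--Lehner involution, and let $\mathfrak m$ be the Eisenstein maximal ideal of residue characteristic $p$. It contains $w+1$. Mazur proves that $(T_pJ)_{\mathfrak m}$ is free of rank two over the local Hecke algebra, and that $J[\mathfrak m]\simeq\Z/p\oplus\mu_p$, the first summand being cuspidal \cite[Chapter~II, \S16]{Ma77}.

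The residual Frobenius eigenvalues of $f$ at $q$ are $a_q(f)$ and $qa_q(f)$, and the Eisenstein congruence makes both equal to $1$. Hence $a_q(f)=1$, and $f$ belongs to $\mathfrak m$. Extending scalars along its eigenvalues, we obtain from $(T_pJ)_{\mathfrak m}$ a lattice $T_f\subset V_f$ with
\[
 T_f/\varpi\simeq\F\oplus\F(1),\qquad\F=\cO/\varpi.
\]
Identify $W$ with the endomorphisms of $T_pB$ of trace zero, and put $T=T_f\otimes W$ and $\overline W=W\otimes\F$. Then
\begin{equation}\label{eq:residual}
 T/\varpi\simeq\overline W\oplus\overline W(1).
\end{equation}
Both summands are irreducible of dimension three, so $H^1(\Q,T)$ is torsion-free.

Let $S=X_0(Mq)$ and let $j_1:S\to X_0(q)$ be the natural map. Let $j:S\to B\times B$ be given by the two degeneracy maps to $X_0(M)$, followed by $\phi$. The idempotent $(1-w)/2$ on the first factor and the idempotents $(1-[-1])/2$ on the other two kill $H^0$ and $H^2$. Applying them to $(j_1,j)_*1$ and projecting, we obtain the Abel--Jacobi class
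\[
 z\in H^1(\Q,T).
\]
Let $\mathcal S\subset H^1(\Q,T)$ be the preimage of $H^1_{\mathrm f}(\Q,T\otimes L)$. Then $z\in\mathcal S$. At primes of good reduction, including $p$, this is a general property of Abel--Jacobi classes \cite{Ne}. At $\ell\mid Mq$, the inertia invariants of $T\otimes L$ have negative weights. Hence $H^0(\Q_\ell,T\otimes L)=0$, and self-duality and the Euler characteristic formula give $H^1(\Q_\ell,T\otimes L)=0$.

\begin{proposition}\label{prop:flach}
The class $z$ is nonzero modulo $\varpi$.
\end{proposition}

\begin{proof}
Consider the modular unit $u(\tau)=q^{-6}\Delta(\tau)/\Delta(q\tau)$ on $Y_0(q)$. It satisfies $u\circ w=u^{-1}$, and its divisor $(q-1)((0)-(\infty))$ is divisible by $p$. Its Kummer class therefore extends uniquely to a class $u\in H^1(X_0(q),\mu_p)$, with $w^*u=-u$. The functional $\langle\,\cdot\,,u\rangle$ is the Weil pairing with a cuspidal point of $J[\mathfrak m]$, so it induces a map $T_f/\varpi\to\F(1)$.

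Apply Lemma~\ref{lem:descent} modulo $\varpi$, with $C_1=X_0(q)$, $Z=B\times B$ and $e_1=(1-w)/2$. It identifies the image of $z$ in $H^1(\Q,\overline W(1))$, up to sign, with the corresponding component of Flach's class
\[
 j_*(j_1^*u)\in H^3(B\times B,\mu_p^{\otimes2}).
\]

We compute the ramification of this class at $q$ as in \cite{Fl}. The surface $B\times B$ has good reduction there. The restriction of the class to inertia is its residue in $H^2((B\times B)_{\overline\F_q},\mu_p)$, which is the cycle class of the pushforward of the vertical divisor of $u$ on the Deligne--Rapoport model of $S$. The special fibre of this model consists of two copies of $X_0(M)$. The expansion at $\infty$ shows that $u$ has order $-6$ along one of them, and hence order $6$ along the other. Their pushforwards are $\deg\phi$ times the graph of the Frobenius endomorphism $\mathsf F$ of $B_{\F_q}$, and $\deg\phi$ times its transpose. The component of the residue in $\End(B[p])$ is therefore
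\[
 \pm6\deg\phi\cdot(\mathsf F-\hat{\mathsf F}).
\]
This endomorphism has trace zero, so it lies in $\overline W$. It is nonzero, because $(\mathsf F-\hat{\mathsf F})^2=a_q(B)^2-4q\not\equiv0\pmod p$.
\end{proof}

\subsection{The upper bound}

For $D=\overline W$ or $\overline W(1)$, let $\mathrm{Sel}(D)\subset H^1(\Q,D)$ consist of the classes which are unramified away from $p$ and satisfy the Fontaine--Laffaille condition at $p$.

\begin{lemma}\label{lem:wiles}
The representation $B[p]$ is ramified at every prime dividing $M$, and $\mathrm{Sel}(\overline W)=\mathrm{Sel}(\overline W(1))=0$.
\end{lemma}

\begin{proof}
A prime not dividing $M$ divides the congruence number of $B$ if and only if it divides $\deg\phi$ \cite[Theorem~2.1]{ARS}. The Hecke algebra of level $M$, localized at $B[p]$, is therefore $\Z_p$. Level lowering \cite{Ri} gives the first assertion, so $M$ is the minimal level of $B[p]$. By the theorem of Wiles and Taylor--Wiles \cite[Theorem~3.42]{DDT}, the minimal flat deformation ring of $B[p]$ equals this Hecke algebra. Its reduced tangent space $\mathrm{Sel}(\overline W)$ is thus zero.

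The local conditions defining $\mathrm{Sel}(\overline W(1))$ are dual to those for $\overline W$. In the Greenberg--Wiles formula \cite[\S2.3]{DDT}, the place $p$ contributes $1$ to the difference of the two dimensions, the real place contributes $-1$, and all other terms vanish. Hence the two groups have the same dimension.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\dim_\F\mathcal S/\varpi\mathcal S\leq1$.
\end{proposition}

\begin{proof}
Since $\mathcal S$ is saturated in $H^1(\Q,T)$, the space $\mathcal S/\varpi\mathcal S$ injects into $H^1(\Q,T/\varpi)$. We examine its image at each prime.

Let $\ell\neq p,q$. Inertia at $\ell$ acts trivially on $T_f$. It acts on $W$ either trivially or, by Lemma~\ref{lem:wiles}, through a unipotent element whose reduction has a single Jordan block. In both cases $H^1(I_\ell,T)$ is torsion-free, so the classes of $\mathcal S$ are unramified at $\ell$.

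At $p$, the representation $T\otimes L$ is crystalline, and its Hodge--Tate weights lie in an interval of length $3\leq p-2$ containing $0$. By \cite[Lemma~4.5]{BK}, the classes of $\mathcal S$ reduce to Fontaine--Laffaille extensions. This condition respects the decomposition \eqref{eq:residual}, because the Fontaine--Laffaille functor is fully faithful in this range. Lemma~\ref{lem:wiles} now shows that restriction to inertia at $q$ is an injection
\[
 \mathcal S/\varpi\mathcal S\hookrightarrow\Hom(I_q,T/\varpi)^{\mathrm{Fr}_q=1}.
\]

The Frobenius eigenvalues of $B$ at $q$ are distinct modulo $p$. As a representation of $G_{\Q_q}$, we can therefore write $W=\Z_p\oplus W'$, where Frobenius has no eigenvalue $1$ on $W'/p$. Since $q\equiv1\pmod p$, the summand $T_f\otimes W'$ contributes nothing to the target. For the other summand, $a_q(f)=1$ gives an exact sequence of $G_{\Q_q}$-modules
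\[
 0\longrightarrow\cO(1)\longrightarrow T_f\longrightarrow\cO\longrightarrow0
\]
with nonzero monodromy. Then $H^1(\Q_q,V_f)=0$, so $H^1(\Q_q,T_f)$ is torsion and maps to zero in the torsion-free module $\Hom(G_{\Q_q},\cO)$. Every class in it therefore comes from $H^1(\Q_q,\cO(1))$. It follows that the image of $\mathcal S/\varpi\mathcal S$ lies in $\Hom(I_q,\F(1))$, which has dimension one.
\end{proof}

\begin{proof}[Proof of Theorem~D]
The $\cO$-module $\mathcal S$ is finitely generated and torsion-free. By Propositions~\ref{prop:flach} and~\ref{prop:upper}, the class $z$ is a basis of $\mathcal S/\varpi\mathcal S$. Hence $\mathcal S$ is free of rank one with generator $z$, and the theorem follows after inverting $p$.
\end{proof}

\end{document}
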